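# Lusztig's conjecture on Hecke algebra parameters over local function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig conjectured that the affine Hecke algebra of any Bernstein block of a reductive group over a non-archimedean local field has the parameters of a unipotent block. We prove this for every connected reductive group over every local function field, with no restriction on the characteristic or the depth. Over $p$-adic fields we prove that all parameters are integral powers of $p$. This gives the conjecture there for all components of rank one or of simply laced type.

## 1. Introduction

Let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$. Let $G$ be a connected reductive $F$-group. A Bernstein block of complex representations of $G(F)$ is given by a Levi subgroup $M$ and the torus $\mathcal O$ of unramified twists of a supercuspidal representation $\sigma$ of $M(F)$. Solleveld [So1] attaches to it an affine Hecke algebra, with a reduced root system $R$. We recall its parameters from [So2, §1].

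Each $\alpha\in R$ determines a function $X_\alpha$ on $\mathcal O$ and a Levi subgroup $M_\alpha$ in which $M$ is maximal. Choose a suitable unitary base point $\sigma$, fixed by $W(R)$, with all $X_\alpha(\sigma)=1$. Silberger's formula for Harish-Chandra's $\mu$-function then reads
$$
\mu^{M_\alpha}=\mathrm{const}\cdot
\frac{(1-X)(1-X^{-1})}{(1-q^{-a}X)(1-q^{-a}X^{-1})}\cdot
\frac{(1+X)(1+X^{-1})}{(1+q^{-b}X)(1+q^{-b}X^{-1})}. \tag{1}
$$
Here $X=X_\alpha$, and $a=a_\alpha$, $b=b_\alpha$ are real numbers with $a\ge b\ge0$ and $a>0$. They are $W(R)$-invariant, and $b>0$ is possible only for short roots in type $B_n$, $n\geq1$. For any other Levi subgroup in which $M$ is maximal, $\mu$ is constant on $\mathcal O$. The poles of (1) are the non-unitary reducibility points of induction from $M$ to $M_\alpha$.

If $a=b$, we replace $\alpha$ by $2\alpha$ and $(a,b)$ by $(2a,0)$. This preserves (1), and amounts to moving a Coxeter generator of weight zero into the group of length-zero elements. So **we always assume $a>b$**.

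The *labels* are $\lambda(\alpha)=a+b$ and $\lambda^*(\alpha)=a-b$. The Coxeter generators of the Hecke algebra have parameters $q^{\lambda(\alpha)}$ and $q^{\lambda^*(\alpha)}$.

**Conjecture** (Lusztig [Lu2, 1(a)]). *On each irreducible component of $R$, the parameters have the form $q_0^{L(s)}$, where $q_0$ is a power of $p$ and $L$ is a weight function occurring for unipotent representations in* [Lu1].

Solleveld [So2] conjectures in addition that the labels are integers.

**Previous results.** Solleveld [So2] proved the conjecture for:

- principal series of quasi-split groups;
- inner forms of type $A$;
- groups isogenous to pure inner forms of quasi-split classical groups;
- groups of types $G_2$, $F_4$, $E_6$ and ${}^3D_4$;
- components of $R$ of type $F_4$.

Ohara [O] proved it in depth zero. Using [AFMO], he also proved it when $G$ splits over a tame extension and $p$ does not divide the order of the absolute Weyl group. For small $p$ this left open, in either characteristic, the groups of types $E_7$ and $E_8$ and the quaternionic classical groups. Even the rationality of reducibility points was known only in special cases, such as [Sh] and [AH]. In general, [KSV] shows that $q^a$ and $q^b$ are algebraic numbers.

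**Theorem A.** *Let $\operatorname{char}F=p$. For every $G$ and every Bernstein block, the labels are positive integers. On each irreducible component of $R$ they are $d$ times an entry of the following table, for a positive integer $d$. Here $x\ge x'\ge1$ are integers.*

| Type | Labels | Values |
|---|---|---|
| rank one | $(\lambda,\lambda^*)$ | $(x,x')$ |
| $A_n,D_n,E_n$, $n\ge 2$ | $\lambda$ | $1$ |
| $B_n$ | $(\lambda_{\rm long};\lambda_{\rm short},\lambda^*_{\rm short})$ | $(1;x,x')$, $(2;x,x')$; also $(3;3,1)$ if $n=2$ and $(4;1,1)$ if $n=3$ |
| $C_n$ | $(\lambda_{\rm long},\lambda_{\rm short})$ | $(x,1)$, $(x,2)$ |
| $F_4$ | $(\lambda_{\rm long},\lambda_{\rm short})$ | $(1,1),(1,2),(2,1),(4,1)$ |
| $G_2$ | $(\lambda_{\rm long},\lambda_{\rm short})$ | $(1,1),(1,3),(3,1),(9,1)$ |

*For $B_2=C_2$ either row may apply. In particular, Lusztig's conjecture holds over $F$, with $q_0=q^d$.*

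Up to scaling, all entries occur in [Lu1]; compare [So2, Table 1]. The two isolated entries of type $B_n$ are not printed in the latter table. They come from the cuspidal unipotent representations of the parahoric subgroups of type $B_2$ in $F_4$ and of type $D_4$ in $E_7$.

**Theorem B.** *Let $\operatorname{char}F=0$. For every $G$ and every Bernstein block, $q^{\lambda(\alpha)}$ and $q^{\lambda^*(\alpha)}$ are integral powers of $p$. Hence $a_\alpha$ and $b_\alpha$ are rational, and Lusztig's conjecture holds on every component of rank one or of simply laced type.*

In characteristic zero we do not determine the ratios of the labels on the remaining components.

**Method.** Blondel, Henniart and Stevens [BHS], following Shahidi and Mœglin, compare the shape of $\mu$ with its expression through $\gamma$-factors. They use this comparison to read off a Langlands parameter from known reducibility points. We run it in the opposite direction, for all groups. It forces the Jordan blocks of the parameter to tile an interval, and we classify the Lie algebras in which such tilings exist. We do not need to know that supercuspidal representations have discrete parameters, and we use none of the earlier cases of the conjecture.

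## 2. Langlands parameters

In §§2–5, $\operatorname{char}F=p$. Fix $\ell\ne p$ and an isomorphism $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$. We use finite Galois forms of $L$-groups. Let $\mathrm{Fr}\in W_F$ be a Frobenius element, of degree $1$.

Genestier and Lafforgue [GeL] attach a semisimple parameter $\psi_\pi:W_F\to{}^LG$ to each irreducible representation $\pi$. This is compatible with normalized parabolic induction and with character twists. Suppose $\Pi$ is a cuspidal automorphic representation with central character of finite order, and $\rho$ is a global parameter of $\Pi$ in the sense of [VL]. Then $\psi_{\Pi_v}$ is the semisimplification of $\rho|_{W_v}$ at every place $v$.

Put $Z=(Z(\hat M)^{W_F})^\circ$. Each $z\in Z$ defines an unramified character $\chi_z$ of $M(F)$, and all unramified characters arise in this way. Twisting by $\chi_z$ multiplies the parameter by $z^{\deg}$.

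A semisimple parameter has a unique polar decomposition
$$\psi(w)=\psi_c(w)\,q^{\deg(w)\xi},$$
where $\psi_c$ is bounded and $\xi\in\hat{\mathfrak g}$ is hyperbolic and fixed by $\psi_c$. We say that $\psi$ is *of tempered type* if $2\xi$ is the neutral element of a possibly zero $\mathfrak{sl}_2$-triple in $\hat{\mathfrak g}^{\psi_c(W_F)}$. Equivalently, $\psi$ is the semisimple parameter underlying a tempered parameter of $W_F\times \mathrm{SL}_2(\mathbb C)$.

Gan, Harris and Sawin [GHS] prove the next result under restrictions on $p$. We follow their use of weights, with a different globalization that works for all $p$.

**Proposition 1.** *If $\pi$ is tempered, then $\psi_\pi$ is of tempered type.*

*Proof.* Extend $G$ to a global field $k$ with $k_v=F$ [GL, Cor. 1.2]. Choose another place $w$ at which $G$ is split, with split maximal torus $T$. If the residue field at $w$ is large, $T(\mathfrak o_w)$ has a depth-zero character $\chi_0$ with trivial stabilizer in the Weyl group. View $\chi_0$ as a character of an Iwahori subgroup. Let $\mathcal C$ be the set of cuspidal $\Pi$, with central character of finite order, such that $\Pi_w$ contains $\chi_0$.

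*Step 1: for $\Pi\in\mathcal C$, the parameter $\psi_{\Pi_v}$ is of tempered type.* The cuspidal support of $\Pi_w$ is $(T,\chi)$ with $\chi$ extending $\chi_0$. Since $\Pi_w$ is unitary, $\bar\chi^{-1}$ is Weyl conjugate to $\chi$. Both restrict to $\chi_0$, so they are equal. Thus $\chi$ is unitary and $\psi_{\Pi_w}$ is bounded.

Let $\rho$ be a global parameter of $\Pi$, and let $r$ be a faithful representation of the $L$-group. Each irreducible constituent of $r\circ\rho$ is $\iota$-pure of some real weight [LL, VII.6]. Evaluating its determinant on $W_w$ shows that the weight is $0$. By [De, 1.8.4], the $i$-th graded piece of the monodromy filtration at $v$ has weight $i$. This says that the parameter of $W_F\times\mathrm{SL}_2$ attached to $\rho|_{W_v}$ is tempered.

*Step 2: $\pi$ is weakly contained in $\{\Pi_v:\Pi\in\mathcal C\}$.* Choose two further split places $w'$ and $w''$. Let $f_w$ be $\chi_0$ extended by zero, and let $f_{w'}\neq0$ be a compactly supported supercusp form. Given $f_v,h\in C_c^\infty(G(F))$, put $f=f_v\otimes f_w\otimes f_{w'}\otimes1_K$, where $K$ is compact open at the remaining places.

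Let $\Xi$ be a lattice in the $k_{w''}$-points of the maximal $k$-split central torus. Write $\mathsf R$ for right translation. Take $\Xi$ sufficiently sparse, and then $K$ sufficiently small at $w''$. The union of the supports of $f$ and $\mathsf R(h)f$ then injects into $G(k)\Xi\backslash G(\mathbb A)$, so forming Poincaré series preserves both $L^2$-norms. The Poincaré series of $f$ is cuspidal and lies in a sum of members of $\mathcal C$. Hence
$$\|\mathsf R(h)f_v\|_2\le \sup_{\Pi\in\mathcal C}\|\Pi_v(h)\|\cdot\|f_v\|_2 .$$
So the regular representation, and therefore $\pi$, is weakly contained in the $\Pi_v$.

*Step 3: passing to the limit.* Cuspidal support is continuous in the Fell topology [Ta]. So there are unramified twists of the cuspidal support of $\pi$, tending to the trivial twist, whose parameters $\psi_n$ are of tempered type. Write $(\psi_{c,n},\xi_n)$ for their polar decompositions and $(\psi_c,\xi)$ for that of $\psi_\pi$. Then $\xi_n\to\xi$, and $\psi_{c,n}=u_n^{\deg}\psi_c$ with $u_n\to1$ commuting with $\psi_c$.

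For large $n$ we have $\hat{\mathfrak g}^{\psi_{c,n}}\subset\hat{\mathfrak g}^{\psi_c}$, so $2\xi_n$ is neutral in the reductive algebra $\hat{\mathfrak g}^{\psi_c}$. Neutral elements form finitely many closed conjugacy classes. Thus $2\xi$ is neutral. ∎

The next result is the divisor form of Gan and Lomelí's formula for the Plancherel measure [GL, §6]. We include the argument in order to cover groups that are not quasi-split.

**Proposition 2.** *Let $M$ be maximal in $G$, let $\sigma$ be supercuspidal with parameter $\psi$, and put $U=(\hat{\mathfrak g}/\hat{\mathfrak m})^{\psi(I_F)}$. Then $z\mapsto\mu^G(\sigma\otimes\chi_z)$ has the same divisor on $Z$ as*
$$
\frac{\det(1-z\psi(\mathrm{Fr})\mid U)}{\det(1-q^{-1}z\psi(\mathrm{Fr})\mid U)}. \tag{2}
$$

*Proof.* Let $r$ be the self-dual representation $\hat{\mathfrak g}/\hat{\mathfrak m}$ of ${}^LM$. Up to a monomial, (2) is $\gamma(0,r\circ\psi_{\sigma\otimes\chi_z})$. Recall that $\gamma$-factors depend only on semisimplifications. We may assume that $\sigma$ has central character of finite order. It suffices to consider the twists $\delta_P^s$, where $P$ is a parabolic subgroup with Levi factor $M$.

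Globalize $(G,P,M)$ over a field with completion $F$ at a place $v_0$. By weak approximation and Krasner's lemma, there is a finite separable extension $k$ in which $v_0$ splits completely, and over which $G$ is unramified at all places not above $v_0$. Let $S_0$ be the set of places above $v_0$.

Extend the central characters at $S_0$ to an automorphic character of finite order of the connected centre of $M$. To do so, embed that torus in an induced torus and apply the Grunwald–Wang theorem. By [GL, Thm. 1.1], there is then a cuspidal representation $\Pi$ of $M(\mathbb A)$ with this central character, such that $\Pi_v\cong\sigma$ for $v\in S_0$ and every other $\Pi_v$ is a principal series constituent. Let $\rho$ be its global parameter.

Let $S\supset S_0$ be a large finite set of places. The global intertwining operators between $P$ and its opposite compose to the identity [MW, IV.1.10]. By the Gindikin–Karpelevich formula,
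$$\prod_{v\in S}\mu(\Pi_v\otimes\delta_P^s)\ \sim\ \frac{L^S(0,r\circ\rho_s)}{L^S(1,r\circ\rho_s)}\ \sim\ \prod_{v\in S}\gamma(0,r\circ\rho_{s,v}).$$
Here $\rho_s$ is the twisted parameter and $\sim$ means equality of divisors. The second relation is the functional equation of Galois $L$-functions.

For $v\notin S_0$ the local factors on the two sides agree. This is the principal series case for quasi-split groups, which follows from multiplicativity and the calculations for $\mathrm{SL}_2$ and $\mathrm{SU}_3$; see [Lo] and [GL, §6]. Cancel these factors and divide the divisors by $|S_0|$. ∎

## 3. Tilings

Return to an arbitrary block, with its unitary base point $\sigma$. By Proposition 1 there is a tempered parameter $\phi:W_F\times\mathrm{SL}_2\to{}^LM$ with
$$\psi_\sigma(w)=\phi(w)q^{\deg(w)H/2},$$
where $H$ is the neutral element of the $\mathrm{SL}_2$. Write $S_j$ for the irreducible $\mathrm{SL}_2$-module of dimension $j$.

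Put $V=X_*(Z)\otimes\mathbb R$. We regard the roots $\alpha\in R$ as linear forms on $V$, through
$$X_\alpha(\sigma\otimes\chi_z)=e^{2\pi i\alpha(y)}q^{\alpha(\nu)},\qquad z=e^{2\pi iy}q^\nu,\quad y,\nu\in V.$$
"Weight" will mean a nonzero weight of $Z$. Each line $D\subset V^*$ containing a weight of $\hat{\mathfrak g}$ corresponds to a Levi subgroup $M_D$ in which $M$ is maximal. The algebra $\hat{\mathfrak m}_D$ is the sum of $\hat{\mathfrak m}$ and the weight spaces on $D$. For $\alpha\in R$ we have $M_{\mathbb R\alpha}=M_\alpha$.

For $y\in V$, let $\mathfrak g(y)$ be the reductive subalgebra of $\hat{\mathfrak g}$ fixed by $\phi(I_F)$ and by $e^{2\pi iy}\phi(\mathrm{Fr})$. Put
$$\mathfrak l=\mathfrak g(y)\cap\hat{\mathfrak m},\qquad \mathfrak g_D(y)=\mathfrak g(y)\cap\hat{\mathfrak m}_D .$$
The algebra $\mathfrak l$ is a Levi subalgebra of $\mathfrak g(y)$. It contains the image of $\mathfrak{sl}_2$ and does not depend on $y$. If $D=\mathbb R\alpha$, then **$\mathfrak g_D(y)$ depends only on $\alpha(y)$**. Let $\mathfrak n_D(y)$ be the sum of its weight spaces on the ray $\mathbb R_{>0}\alpha$.

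For $\alpha\in R$ define
$$\kappa_y(\alpha)=\begin{cases}a_\alpha&\text{if }\alpha(y)\in\mathbb Z,\\ b_\alpha&\text{if }\alpha(y)\in\frac12+\mathbb Z,\\0&\text{otherwise.}\end{cases}$$
Extend this along the line by $\kappa_y(t\alpha)=|t|\kappa_y(\alpha)$. Put $\kappa_y=0$ on lines containing no root.

**Lemma 3 (tiling).** *Let $D=\mathbb R\alpha$. Decompose $\mathfrak n_D(y)$ into irreducible $Z\times\mathrm{SL}_2$-modules. To a summand of weight $t\alpha$ and type $S_j$, attach the interval*
$$\Big[\frac{j-1}{2t},\ \frac{j+1}{2t}\Big].$$
*These intervals, counted with multiplicity, tile $[0,\kappa_y(\alpha)]$. In particular, $\mathfrak n_D(y)=0$ if and only if $\kappa_y(\alpha)=0$.*

*Proof.* Apply Proposition 2 to $M_D$, at $z=e^{2\pi iy}q^\nu$ with $s=\alpha(\nu)$ real. Only eigenvectors in $\mathfrak g(y)$ contribute zeros or poles. The factors from a summand and its dual telescope, and have the same real divisor as
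$$\frac{(ts)^2-\big(\frac{j-1}2\big)^2}{(ts)^2-\big(\frac{j+1}2\big)^2}.$$
By (1), the product of these functions has the divisor of $s^2/(s^2-\kappa_y(\alpha)^2)$. So the sum of the indicator functions of the intervals has the same jumps as the indicator function of $[0,\kappa_y(\alpha)]$. ∎

**Proposition 4.** *The labels are integers. Moreover, $\lambda(\alpha)$ is the number $N$ of irreducible $\mathrm{SL}_2$-summands of $\hat{\mathfrak n}_\alpha^{\phi(I_F)}$, where $\hat{\mathfrak n}_\alpha$ is the positive part of $\hat{\mathfrak m}_{\mathbb R\alpha}$. That is, $\lambda(\alpha)$ is the degree of $L(s,\hat{\mathfrak n}_\alpha\circ\phi)^{-1}$ in $q^{-s}$.*

*Proof.* Choose the $N$ summands so that $Z$ and $\phi(\mathrm{Fr})$ act on each by scalars. A summand of weight $t\alpha$ lies in $\mathfrak g(y)$ exactly when $\alpha(y)$ belongs to a certain arithmetic progression of step $1/t$. By Lemma 3 this progression lies in $\frac12\mathbb Z$, so $1/t\in\frac12\mathbb Z$. The interval of the summand has length $1/t$. Hence $2a,2b\in\mathbb Z$.

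Now add the lengths of all intervals as $\alpha(y)$ runs over $[0,T]$. Each summand contributes $T+O(1)$, while Lemma 3 gives the total $(a+b)T+O(1)$. Thus $a+b=N$, and $a-b=N-2b\in\mathbb Z$. ∎

The next lemma replaces the discreteness of $\phi$. We use two standard facts about a neutral element $2Y$ [CM, Ch. 3]. If $Y$ is dominant, then simple roots take values in $\{0,\frac12,1\}$ on $Y$. Also, $Y$ is conjugate to $-Y$.

**Lemma 5.** *Suppose $\kappa_y(\alpha)>0$, and put $D=\mathbb R\alpha$. Let $\nu\in V\cap[\hat{\mathfrak m}_D,\hat{\mathfrak m}_D]$ satisfy $\alpha(\nu)=\kappa_y(\alpha)$, and put $Y=H/2+\nu$.*

1. *The element $2Y$ is neutral in $\mathfrak g_D(y)$. The least eigenvalue of $Y$ on $\mathfrak n_D(y)$ is $1$, with multiplicity one.*
2. *The Levi subalgebra $\mathfrak l$ is maximal in $\mathfrak g_D(y)$, and $\nu\in[\mathfrak g_D(y),\mathfrak g_D(y)]$.*
3. *Let $\beta$ be the smallest weight of $\mathfrak n_D(y)$, and let $d_i$ be the multiplicity of $i\beta$. Then $2\kappa_y(\beta)\in\mathbb Z$ and*
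$$\kappa_y(\beta)^2=\sum_{i\ge1}d_i/i^2. \tag{3}$$

*Proof.* The function $\mu^{M_D}$ has a pole at $z=e^{2\pi iy}q^\nu$. By [Si], the representation of $M_D(F)$ induced from $\sigma\otimes\chi_z$ has a subquotient that is square-integrable modulo the centre. Proposition 1, applied to this subquotient, says that $2Y$ is neutral in $\mathfrak g_D(y)$.

On a summand of weight $t\alpha$ and type $S_j$, the least eigenvalue of $Y$ is
$$1+t\Big(\kappa_y(\alpha)-\frac{j+1}{2t}\Big).$$
This is at least $1$, with equality only for the last interval of the tiling. This proves part 1.

Choose a Cartan subalgebra of $\mathfrak l$ containing $H$, and positive roots of $\mathfrak l$ making $H$ dominant. Add the roots of $\mathfrak n_D(y)$. Then $Y$ is dominant. Every simple root outside $\mathfrak l$ takes a value at least $1$ and at most $1$ on $Y$. By part 1 there is exactly one such root. Since $H$ and $2Y$ both lie in the derived algebra, so does $\nu$. This proves part 2.

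That simple root restricts to $\beta$, and its root space belongs to the last interval. Hence $\kappa_y(\beta)=(j+1)/2$ for some $j$. Finally, use $\beta$ as the coordinate in Lemma 3. For a summand of weight $i\beta$ and type $S_j$, the squares of the two endpoints differ by $j/i^2$. Summing gives (3). ∎

By part 2, $\mathfrak g_D(y)$ has a unique simple ideal $\mathfrak s_D(y)$ not contained in $\mathfrak l$. It is generated by its nonzero weight spaces. Its Dynkin diagram has one *marked* node, namely the node outside $\mathfrak l$.

Part 2 also shows that every coroot of $\mathfrak g(y)$ lies in $[\mathfrak l,\mathfrak l]+\operatorname{Lie}Z$. Therefore
$$\operatorname{centre}(\mathfrak l)=\operatorname{Lie}Z+\operatorname{centre}(\mathfrak g(y)).$$
So we may identify the weights of $\mathfrak g(y)$ with its roots restricted to the full centre of $\mathfrak l$. In particular, the simple ideals not contained in $\mathfrak l$ correspond to the irreducible components of the set of lines on which $\kappa_y\ne0$.

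## 4. The algebras $\mathfrak g(y)$

In this section we fix $y$ and write $\kappa=\kappa_y$. We project $H$ and $Y$ to the ideal under consideration, and number nodes as in Bourbaki.

**Lemma 6.** *Suppose $\mathfrak s_D(y)=\mathfrak{sl}(E\oplus E')$, with Levi subalgebra preserving $E$ and $E'$. Then $E\cong E'\cong S_k$ as $\mathrm{SL}_2$-modules, for some $k$. In particular, the marked node is the middle node.*

*Proof.* There is only one positive weight, so Lemma 3 gives
$$\operatorname{Hom}(E',E)=S_1\oplus S_3\oplus\cdots\oplus S_{2k-1}$$
for some $k$. The eigenvalues of $Y$ on $E\oplus E'$ are therefore congruent modulo $\mathbb Z$. Since $2Y$ is neutral, their multiplicities are symmetric about $0$ and weakly decrease away from $0$.

Let $x$ be the least eigenvalue on $E$. By Lemma 5(1), the greatest eigenvalue on $E'$ is $x-1$, and both are simple. After dualizing if necessary, we may assume $x>0$. All eigenvalues on $E$ are then simple.

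The multiple eigenvalues therefore all come from $E'$. They form a finite set that is symmetric about $0$, and also about the nonzero scalar by which $\nu$ acts on $E'$. Such a set is empty. Thus $E$ and $E'$ are irreducible. They are isomorphic because $S_1$ occurs in $\operatorname{Hom}(E',E)$. ∎

**Lemma 7.** *Suppose $\mathfrak s_D(y)$ has type $B_2$, $B_3$, $C_3$, $D_4,\dots,D_7$, $E_6$ or $E_7$. Then its type is $B_2$, $B_3$, $D_5$, $D_7$ or $E_6$, and the marked node is node $2$.*

*Proof.* By (3), the number $4\sum d_i/i^2$ is a perfect square. Here $d_i$ counts the roots with coefficient $i$ at the marked node. The values are as follows, where $*$ denotes a non-integer.

| Type | Values at nodes $1,2,\dots$ |
|---|---|
| $B_2$ | 12, 9 |
| $B_3$ | 20, 25, 15 |
| $C_3$ | 17, 19, 24 |
| $D_4$ | 24, 33, 24, 24 |
| $D_5$ | 32, 49, 51, 40, 40 |
| $D_6$ | 40, 65, 75, 70, 60, 60 |
| $D_7$ | 48, 81, 99, 102, 90, 84, 84 |
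| $E_6$ | 64, 81, 85, $*$, 85, 64 |
| $E_7$ | 129, 147, $*$, $*$, $*$, 138, 108 |

For $E_6$, the sequences $(d_i)$ at nodes $1$ to $4$ are $(16)$, $(20,1)$, $(20,5)$, $(18,9,2)$. For $E_7$ they are $(32,1)$, $(35,7)$, $(30,15,2)$, $(24,18,8,3)$, $(30,15,5)$, $(32,10)$, $(27)$.

It remains to exclude node $1$ of $E_6$, as node $6$ is symmetric to it. In that case $\kappa(\beta)=4$ and $\mathfrak n_D(y)=S_1\oplus S_3\oplus S_5\oplus S_7$. So $Y$ has integral eigenvalues, and the highest root takes the value $7$.

Let $Y_i\in\{0,1\}$ be the values of the simple roots. Since $Y$ is conjugate to $-Y$, we have $Y_6=Y_1=1$ and $Y_5=Y_3$. Also $Y_3=1$, since otherwise the eigenvalue $1$ would occur twice in $\mathfrak n_D(y)$. The highest root now gives $7=6+2Y_2+3Y_4$, which is impossible. ∎

**Proposition 8.** *Let $\mathfrak g$ be a simple ideal of $\mathfrak g(y)$ whose weights span a space of dimension $n\ge2$. Then one of the following holds.*

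1. *The algebra $\mathfrak l\cap\mathfrak g$ is a Cartan subalgebra.*
2. *The algebra $\mathfrak g$ has type $A$, and the weights form a system of type $A_n$.*
3. *We have $\mathfrak g=\mathfrak{so}_{2kn+v}$ with $v\neq2$, or $\mathfrak g=\mathfrak{sp}_{2kn+v}$. The Levi subalgebra is $\mathfrak{gl}_k^n\times\mathfrak{so}_v$ or $\mathfrak{gl}_k^n\times\mathfrak{sp}_v$. Either $k=1$, or $k=2$ and $\mathfrak g$ is orthogonal. In the standard coordinates,*
$$\kappa(e_i\pm e_j)=k,\qquad \kappa(e_i)\in\tfrac12\mathbb Z.$$
*If $k=2$, then $\kappa(e_i)\in\frac12+\mathbb Z$ and $\kappa(e_i)^2=2v+\frac14$.*
4. *The algebra $\mathfrak g$ is $E_6$ with Levi nodes $\{1,3,5,6\}$, or $E_7$ with Levi nodes $\{2,5,7\}$. The weights form a system of type $G_2$, respectively $F_4$. Long weights have multiplicity $1$. Short weights have multiplicity $9$, respectively $4$.*

*Proof. Classical types.* Type $A$ gives case 2. Otherwise, Lemma 6 applied to the lines $\mathbb R(e_i-e_j)$ shows that all general linear blocks have the same size $k$, and that $\mathrm{SL}_2$ acts on each through $S_k$.

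The weight space of $2e_i$ is $\operatorname{Sym}^2S_k$ in the symplectic case and $\Lambda^2S_k$ in the orthogonal case. The dimensions of its summands decrease in steps of $4$, down to $1$ or $3$. In the coordinate $e_i$, their intervals have length $\frac12$, while the intervals from the weight $e_i$ have length $1$.

If $S_3$ occurs in weight $2e_i$, the gap $[0,\frac12]$ cannot be filled. If $S_1$ and $S_5$ occur, the gap $[\frac12,1]$ cannot be filled. So this weight space is $0$ or $S_1$, which gives the stated values of $k$. The formulas for $\kappa$ follow from Lemma 3 and (3).

*Exceptional types.* Let $J$ be the set of nodes of $\mathfrak l\cap\mathfrak g$. For $i\notin J$, let $C(i)$ be the component of $J\cup\{i\}$ containing $i$. It is the marked diagram of some $\mathfrak s_D(y)$. It is a proper subdiagram because $n\geq 2$, so Lemmas 6 and 7 apply to it. In type $G_2$ we have $J=\emptyset$.

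In type $F_4$, if $J\ne\emptyset$ then $C(3)=\{2,3\}$ or $C(2)=\{1,2,3\}$. Then $C(1)$, respectively $C(4)$, has type $A_2$, contradicting Lemma 6.

Now consider type $E$. If $C(2)$ has type $E_6$, then $7\notin J$, and $C(7)$ is a chain of which $7$ is not the middle node. This is impossible. Hence each $C(i)$ is a chain marked in the middle, or $D_5$ or $D_7$ marked at node $2$. In particular, **every node outside $J$ has zero or two neighbours in $J$**.

Suppose $4\in J$. The rule gives $2\in J$. It also gives $1\in J$, since otherwise node $1$ or node $3$ would lie outside $J$ with exactly one neighbour in $J$.

- If $3\in J$, let $i\geq5$ be the first node outside $J$. Then $C(i)$ has type $E_6$ or $E_7$, which is excluded.
- If $3\notin J$, then $C(3)$ must be $\{1,\dots,5\}$. So $6\notin J$, and $C(6)$ is a chain with three nodes on one side of $6$ and at most two on the other. This is excluded too.

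Thus $4\notin J$. If node $4$ has no neighbour in $J$, applying the rule along each arm gives $J=\emptyset$. Otherwise $C(4)$ is a chain with middle node $4$.

- If $3\in J$, then $1\in J$, so $C(4)=\{1,3,4,5,6\}$. A node $7$ could not be the middle of $C(7)$, so $\mathfrak g=E_6$.
- If $3\notin J$, then $2,5\in J$ and $1,6\notin J$. It follows that $C(6)=\{5,6,7\}$. A node $8$ would lie outside $J$ with exactly one neighbour in $J$, so $\mathfrak g=E_7$.

These are the two pairs in case 4. Their restricted root systems and multiplicities are those of the non-split inner forms of $E_6$ and $E_7$ over a local field. ∎

## 5. Proof of Theorem A

Let $R_0$ be an irreducible component of $R$, of rank $n$. Proposition 4 settles rank one and the simply laced types, so assume $R_0$ is neither.

Whenever $\kappa_y>0$ on all of $R_0$, there is a simple ideal of $\mathfrak g(y)$ whose weight lines are exactly the lines of $R_0$. This holds at $y=0$.

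We will use the fact that two irreducible root systems with the same lines have the same Weyl group. Indeed, the linear maps of determinant $\pm1$ permuting the lines form a finite group. Both Weyl groups are generated by the orthogonal reflections in those roots, for an inner product invariant under this group.

### Types $F_4$ and $G_2$

Put $r=2$ for $F_4$ and $r=3$ for $G_2$. At $y=0$ we are in case 1 or case 4 of Proposition 8. The weights form a root system $\Phi$ of the same type as $R_0$. By (3), $\kappa_0$ equals $1$ on long weights and some $m\in\{1,r\}$ on short weights.

For some $d>0$, either $R_0=d\Phi$ or $R_0=d(\Phi_{\rm long}\cup r\Phi_{\rm short})$. Accordingly, $(\lambda_{\rm long},\lambda_{\rm short})$ is $d(1,m)$ or $d(rm,1)$. The number $d$ is a label, hence an integer. These are the entries of the table.

### Types $B_n$ and $C_n$

Whenever $\kappa_y>0$ on all of $R_0$, the corresponding ideal is as in case 3 of Proposition 8. (Case 1 in these types is included in case 3.) Call the lines $\mathbb R(e_i\pm e_j)$ *inner* and the lines $\mathbb Re_i$ *outer*. For $n=2$ this distinction may depend on $y$.

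In type $B_n$, to obtain an entry $(1;x,x')$ or $(2;x,x')$ it suffices to show that
$$\lambda_{\rm short},\ \lambda^*_{\rm short}\in\tfrac12\lambda_{\rm long}\,\mathbb Z. \tag{4}$$
Indeed, take $d=\lambda_{\rm long}$ if it divides both labels. Otherwise one of these integers is an odd multiple of $\lambda_{\rm long}/2$, so $d=\lambda_{\rm long}/2$ is an integer. The same reasoning applies in type $C_n$, with long and short exchanged.

**Case I: $b=0$, and the inner lines at $y=0$ carry the short roots.** Then $R_0=\{c(\pm e_i\pm e_j),\pm2ce_i\}$ for some $c>0$. So $\lambda_{\rm short}=ck$ and $\lambda_{\rm long}=2c\kappa_0(e_1)\in c\mathbb Z$. Since $k\le2$, this gives the row $C_n$.

In the remaining cases write $R_0=\{\pm\varepsilon_i\pm\varepsilon_j,\pm\varepsilon_i\}$. Choose $y_-\in V$ with $\varepsilon_i(y_-)=\frac12$ for all $i$.

**Case II: $b=0$, and the inner lines at $y=0$ carry the long roots.** We may take $\varepsilon_i=ce_i$. Then $\lambda_{\rm long}=ck$ and $\lambda_{\rm short}=\lambda^*_{\rm short}=c\kappa_0(e_1)$. If $k=1$, then (4) holds.

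Suppose $k=2$. We claim that $v=0$ and $n\le3$. Since $b=0$, the weight lines of $\mathfrak g(y_-)$ in the span of $R_0$ are exactly the lines of long roots.

Assume first that $v>0$. As $8v+1$ is a square, $v\ne4$. So $\mathfrak l$ has a unique simple ideal $\mathfrak a$ acting on the $e_1$-weight space with two-dimensional irreducible constituents. It is the $\mathfrak{sl}_2$ in the first block $\mathfrak{gl}_2$. We have
$$\mathfrak a\subset\mathfrak s_{\mathbb R(\varepsilon_1-\varepsilon_2)}(0)=\mathfrak s_{\mathbb R(\varepsilon_1-\varepsilon_2)}(y_-).$$

Choose $y_1$ with $\varepsilon_2(y_1)=1$ and $\varepsilon_i(y_1)=0$ for $i\ne2$. The algebra on the line $\mathbb R\varepsilon_1$ is the same at $y_1$ as at $0$. It has two positive weights, so this line is outer at $y_1$, with the same constant $c$. The equation $\lambda_{\rm long}=ck$ then gives $k=2$ at $y_1$. By its uniqueness, $\mathfrak a$ is again the $\mathfrak{sl}_2$ of the first block. Hence
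$$\mathfrak a\subset\mathfrak s_{\mathbb R(\varepsilon_1+\varepsilon_2)}(y_1)=\mathfrak s_{\mathbb R(\varepsilon_1+\varepsilon_2)}(y_-).$$
But the two algebras $\mathfrak s_{\mathbb R(\varepsilon_1\pm\varepsilon_2)}(y_-)$ commute, because $\mathfrak g(y_-)$ has no other weight line in their plane. They cannot both contain the non-abelian algebra $\mathfrak a$. Thus $v=0$.

If $n\ge4$, then $\mathfrak g(y_-)$ has a simple ideal with weight lines of type $D_n$. By Proposition 8 its weights have multiplicity one. But the weight $e_1-e_2$ has multiplicity $4$, as it does at $y=0$. This proves the claim.

Now $\kappa_0(e_1)=\frac12$, and the labels are $d(4;1,1)$ with $d=c/2=\lambda_{\rm short}\in\mathbb Z$. For $n=3$ this is the isolated entry. For $n=2$ it belongs to the row $C_2$.

**Case III: $b>0$.** Here $\kappa_y>0$ on all of $R_0$ at both $y=0$ and $y=y_-$. On short roots it takes the values $a$ and $b$ respectively.

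On the line $D=\mathbb R(\varepsilon_1-\varepsilon_2)$, the algebra $\mathfrak s=\mathfrak s_D(y)$ is the same at both points. Let $\beta$ be its smallest positive weight. Write $\varepsilon_1-\varepsilon_2=c\beta$ and $m=\kappa_0(\beta)$, so that $\lambda_{\rm long}=cm$.

If $D$ is outer, then $n=2$ and $R_0=\{\pm c'e_i,\frac{c'}2(\pm e_1\pm e_2)\}$. Here $c'=c$ if $\beta$ is some $\pm e_i$, and $c'=2c$ if $\beta$ is some $\pm2e_i$. So at each of the two points, Proposition 8 leaves the following possibilities.

| Position of $D$ | Positive weights on $D$ | Constraint | $\kappa_y(\varepsilon_1)$ |
|---|---|---|---|
| inner, $k=1$ | $\beta$ | $m=1$ | in $\frac c2\mathbb Z$ |
| inner, $k=2$ | $\beta$ | $m=2$ | in $c(\frac12+\mathbb Z)$ |
| outer, orthogonal, $k=1$ | $\beta$ | $m=\sqrt v\in\mathbb Z$ | $c/2$ |
| outer, $v=0$ | $\beta$ | $m=1$ | $ck$ |
| outer, symplectic, $v>0$ | $\beta,2\beta$ | $\mathfrak s=\mathfrak{sp}_{v+2}$ | $c/2$ |
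| outer, $k=2$, $v>0$ | $\beta,2\beta$ | $\mathfrak s=\mathfrak{so}_{v+4}$ | $c$ |

Suppose there is one positive weight. If $m=1$, then $a,b\in\frac c2\mathbb Z$, and (4) holds. If $m=2$, then $a,b\in c(\frac12+\mathbb Z)$, so $a\pm b\in c\mathbb Z$, and (4) holds. If $m\ge3$, then $a=b=c/2$, contrary to $a>b$.

Suppose there are two positive weights. Since $a>b$, the last row applies at $0$ and the previous row applies at $y_-$. So $a=c$ and $b=c/2$. The algebra $\mathfrak s$ is both orthogonal and symplectic, of rank at least two. Thus $\mathfrak s=\mathfrak{so}_5\cong\mathfrak{sp}_4$, and (3) gives $m=\frac32$. The labels are $d(3;3,1)$ with $d=c/2=\lambda^*_{\rm short}\in\mathbb Z$.

This proves Theorem A. ∎

## 6. Proof of Theorem B

Let $\operatorname{char}F=0$. We may assume $G=M_\alpha$. After a twist by an unramified character of $G$, we may assume that $\sigma$ has central character of finite order. Put
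$$Q_1=q^{a+b},\qquad Q_0=q^{a-b},\qquad u_i=(1+Q_i)^{-1}.$$
Use a Haar measure that gives compact open subgroups rational volume. We need four results.

1. Formal degrees are rational ([Me]; see also [KSV, §3]).
2. The group $K_0(G(F))\otimes\mathbb Q$ is spanned by representations induced from compact open subgroups [D1]. The trace $f\mapsto f(1)$ takes the value $\dim\tau/\operatorname{vol}(K)$ on $\operatorname{ind}_K^G\tau$. Hence $e(1)\in\mathbb Q$ for every idempotent $e\in C_c^\infty(G(F))$.
3. The $\ell$-adic Casselman criterion holds [D2]. That is, an irreducible $\overline{\mathbb Q}_\ell$-representation with integral central character is integral if its exponents are $\ell$-adically bounded on the contracting cones.
4. An integral irreducible $\overline{\mathbb Q}_\ell$-representation has integral supercuspidal support [DHKM].

**Rationality.** Let $\mu_0(X)$ be (1) with constant $1$. Let $G^1$ be the subgroup generated by the compact subgroups of $G(F)$. For $f$ in the block and supported on $G^1$, the Plancherel formula [Wa] reads
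$$f(1)=C\int_{\mathcal O_{\rm unit}}\operatorname{tr}I_P^G(\sigma')(f)\,\mu_0(X(\sigma'))\,d\sigma'+\sum_i c_i\operatorname{tr}\delta_i(f). \tag{5}$$
Here $C>0$ and $d\sigma'$ is the invariant probability measure. The $\delta_i$ represent the finitely many twist classes of discrete series in the block. The $c_i$ are rational by result 1.

Direct calculation gives the residues of $\mu_0(X)\,dX/X$ at $0$, $q^{-a}$ and $-q^{-b}$. They are, respectively,
$$Q_1,\qquad -Q_1(1-u_0-u_1),\qquad -Q_1(u_0-u_1).$$
The last one is zero when $b=0$. So the mean of $\mu_0$ on the unit circle is $2Q_1u_1$. Put $C'=CQ_1$.

Let $K$ be a small compact open subgroup with an Iwahori decomposition, and let $e$ be the component in our block of its idempotent $e_K$. The function $e$ is supported on $G^1$, since the block is stable under unramified twists. Applying (5) to $e$ and using result 2 gives
$$2C'u_1\in\mathbb Q. \tag{6}$$

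Choose a strictly contracting element $t\in G^1$ in the split centre of $M$, with $\sigma(t)=1$. After replacing $X$ by $X^{-1}$ if necessary, we have $\chi(t)=X(\sigma\otimes\chi)^m$ for some integer $m>0$. Put $f_n=e*t^n*e_K$. Since $e$ has compact support, $f_n(1)=0$ for large $n$.

By [Ca], the trace of $f_n$ on a representation in the block is the trace of $t^n$ on the $(K\cap M)$-invariants of its unnormalized Jacquet module. The normalized Jacquet module of $\delta_i$ is a twist of $\sigma$ at which $X$ takes a value $x_i\in\{q^{-a},-q^{-b}\}$. Cancelling a common factor in (5), we obtain, for all large $n$,
$$0=2C\oint_{|X|=1}X^{mn}\mu_0(X)\frac{dX}{2\pi iX}+\sum_ic_ix_i^{mn}.$$
Evaluate the integral by residues. Since $a>b$, the two exponentials in $n$ are linearly independent. Therefore
$$C'(1-u_0-u_1)\in\mathbb Q,\qquad C'(u_0-u_1)\in\mathbb Q. \tag{7}$$
The three numbers in (6) and (7) add up to $C'$. Hence $C'$, $u_1$ and $u_0$ are rational, and so are $Q_1$ and $Q_0$.

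**Primes other than $p$.** Let $\ell\ne p$, and identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$. Let $x$ be a pole of $\mu_0$. Choose an unramified character $\chi$, of finite order on the centre of $G$, with $X(\sigma\otimes\chi)=x$.

The representation $I_P^G(\sigma\otimes\chi)$ has two irreducible constituents. Each has a single normalized exponent along $P$, and these take the values $x^m$ and $x^{-m}$ at $t$. Their Jacquet modules along the other proper standard parabolic subgroups vanish.

If $|x|_\ell\ne1$, one of the two exponents decays $\ell$-adically. That constituent is integral by result 3. Its supercuspidal support is not integral, since $t$ acts on it by $x^{\pm m}$. This contradicts result 4.

Thus $q^a$ and $q^b$ are $\ell$-adic units for every $\ell\neq p$. The positive rational numbers $Q_0$ and $Q_1$ are therefore powers of $p$. In rank one and in simply laced type, the table imposes no further condition. This proves Theorem B. ∎

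## References

- [AFMO] J. Adler, J. Fintzen, M. Mishra, K. Ohara, *Reduction to depth zero for tame p-adic groups via Hecke algebra isomorphisms*, arXiv:2408.07805.
- [AH] N. Abe, F. Herzig, *On the irreducibility of p-adic Banach principal series of p-adic reductive groups*, arXiv:2303.13287.
- [BHS] C. Blondel, G. Henniart, S. Stevens, *Reducibility points and characteristic p local fields I: Simple supercuspidal representations of symplectic groups*, arXiv, 2024.
- [Ca] W. Casselman, *Characters and Jacquet modules*, Math. Ann. 230 (1977).
- [CM] D. Collingwood, W. McGovern, *Nilpotent orbits in semisimple Lie algebras*, 1993.
- [D1] J.-F. Dat, *On the $K_0$ of a p-adic group*, Invent. Math. 140 (2000).
- [D2] J.-F. Dat, *ν-tempered representations of p-adic groups, I*, Duke Math. J. 126 (2005).
- [De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
- [DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of p-adic groups*, J. Amer. Math. Soc. 37 (2024).
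- [GeL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978.
- [GHS] W. T. Gan, M. Harris, W. Sawin, *Local parameters of supercuspidal representations*, arXiv:2109.07737.
- [GL] W. T. Gan, L. Lomelí, *Globalization of supercuspidal representations over function fields and applications*, J. Eur. Math. Soc. 20 (2018).
- [KSV] D. Kazhdan, M. Solleveld, Y. Varshavsky, *Rationality properties of complex representations of reductive p-adic groups*, arXiv:2510.24201.
- [LL] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).
- [Lo] L. Lomelí, *The Langlands–Shahidi method over function fields*, arXiv:1507.03625.
- [Lu1] G. Lusztig, *Classification of unipotent representations of simple p-adic groups*, IMRN (1995); II, Represent. Theory 6 (2002).
- [Lu2] G. Lusztig, *Open problems on Iwahori–Hecke algebras*, arXiv:2006.08535.
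- [Me] R. Meyer, *Homological algebra for Schwartz algebras of reductive p-adic groups*, in *Noncommutative geometry and number theory*, 2006.
- [MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, 1995.
- [O] K. Ohara, *On parameters of Hecke algebras for p-adic groups*, arXiv:2505.16040.
- [Sh] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures*, Ann. of Math. 132 (1990).
- [Si] A. Silberger, *Special representations of reductive p-adic groups are not integrable*, Ann. of Math. 111 (1980).
- [So1] M. Solleveld, *Endomorphism algebras and Hecke algebras for reductive p-adic groups*, J. Algebra 606 (2022).
- [So2] M. Solleveld, *Parameters of Hecke algebras for Bernstein components of p-adic groups*, arXiv:2103.13113.
- [Ta] M. Tadić, *Geometry of dual spaces of reductive groups (non-archimedean case)*, J. Analyse Math. 51 (1988).
- [VL] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).
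- [Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques*, J. Inst. Math. Jussieu 2 (2003).
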